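\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Th}{\widehat{T}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rtr}{rtr}
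\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{The simple trace formula without local hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F72; Secondary 11F70, 22E55}

\begin{abstract}
We prove that the strongly regular elliptic terms in the trace formula of a reductive group over a number field determine its entire discrete part. The latter is a limit of finite sums of elliptic orbital integrals, with no local condition on the representations. Consequently, identities between elliptic terms that respect multipliers imply identities between discrete spectra. As an application, we derive the stabilization of the discrete part without the weighted fundamental lemma. We also prove a relative version for diagonally embedded subgroups.
\end{abstract}

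\maketitle
\tableofcontents

\section{Introduction}

Fix a number field $F$ with adele ring $\A$, and a connected reductive $F$-group $G$. Write $[G]:=A_GG(F)\backslash G(\A)$, where $A_G$ is the usual central complement of $G(\A)^1$ in $G(\A)$. For $f\in C_c^\infty(A_G\backslash G(\A))$ put
$$
I_\el(f):=\sum_\gamma \mathrm{meas}(A_GG_\gamma(F)\backslash G_\gamma(\A))\int_{G_\gamma(\A)\backslash G(\A)}f(x^{-1}\gamma x)\,dx .
$$
This finite sum runs over the conjugacy classes in $G(F)$ that are \textbf{strongly regular} (the centralizer $G_\gamma$ is a maximal torus) and \textbf{elliptic} (that torus is anisotropic modulo the center). On the spectral side, let
$$
I_\disc(f)=\sum_\pi a(\pi)\tr\pi(f)
$$
be Arthur's discrete part. It is the trace of $f$ on $L^2_\disc([G])$ plus the discrete contributions of the proper Levi subgroups (see \S\ref{ssec-tf}). Let $I_{\disc,\nu}(f)$ be the subsum over the $\pi$ with infinitesimal character $\nu$.

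The simple trace formula of Deligne and Kazhdan \cite{DKV} gives $I_\el(f)=I_\disc(f)$ when $f$ is supercuspidal at one place and has elliptic support at another. Getz and Hahn \cite{GH} proved a relative formula of this kind for very general subgroups of $G\times G$, again assuming cuspidal image and elliptic support. The local conditions normally used to ensure these hypotheses exclude many representations, for instance the everywhere unramified ones. To reach those in higher rank one has had to analyze the non-elliptic terms. We show that this can be avoided.

Let $K=\prod_vK_v\leq G(\A)$ be a good maximal compact subgroup. A \textbf{type} consists of a finite set $S$ of places containing the infinite and ramified ones, a level at the finite places of $S$, and a finite set of $K_\infty$-types. A function has this type if it is of the form $f_S\otimes 1_{K^S}$, with the given level and $K_\infty$-types on both sides. Every $K_\infty$-finite function has some type. A \textbf{multiplier} is an operation $f\mapsto f_h$ built from Arthur's archimedean multipliers and spherical Hecke operators (see \S\ref{ssec-mult}).

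\begin{thm}\label{thm-main}
Fix a type and an infinitesimal character $\nu$. There are a place $u\notin S$, a function $\phi\in C_c^\infty(G(F_u))$, and multipliers $h_n$ involving no finite place of $S\cup\{u\}$, such that
$$
I_{\disc,\nu}(f)=\lim_{n\to\infty}I_\el\big((f^u\otimes\phi)_{h_n}\big)
$$
for every $f$ of the given type.
\end{thm}

\noindent Here $f^u$ is the component of $f$ away from $u$. Neither $\phi$ nor $h_n$ depends on $f$.

\begin{rems}
(1) Nothing is lost on the left. It includes the CAP representations, the residual spectrum, and the contributions of Levi subgroups.

(2) The main new device is a product of spherical Hecke operators at $r+1$ places, where $r$ is the rank of $G$. The norms of these places form a lacunary sequence of size $e^{O(n)}$. If $\gamma$ lies in a proper Levi subgroup, the product formula forces its orbital integral to vanish at all $r+1$ places. Arthur's weight has degree at most $r$, so the weighted orbital integral vanishes too. Since the operators are spherical, they act on the spectral side by scalars, and the continuous spectrum disappears by dominated convergence.
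\end{rems}

The same $\phi$ and $h_n$ can be used for several groups at once (Theorem \ref{thm-family}). This gives a general comparison principle, Corollary \ref{cor-comp}: a linear relation among elliptic terms that is preserved by these operations also holds among the discrete parts. We illustrate it with endoscopy, using notation recalled in \S\ref{ssec-stab}.

\begin{cor}\label{cor-stab}
For quasi-split $G$ the distribution $S^G_{\disc,\nu}$ is stable, and for every $G$ one has
$$
I^G_{\disc,\nu}(f)=\sum_{G'}\iota(G,G')S^{G'}_{\disc,\nu}(f').
$$
\end{cor}

The statement of this corollary is not new. Arthur \cite{A02} proved it by stabilizing every term of the trace formula, assuming the weighted fundamental lemma. That lemma is due to Chaudouard and Laumon \cite{CL} for split groups and was recently completed by Halleck-Dub\'e \cite{HD}. What is new is that the corollary follows in a page from Theorem \ref{thm-family}, ordinary transfer, the ordinary fundamental lemma, and Langlands' stabilization of the regular elliptic terms.

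We turn to the relative setting. Let $\pi$ be a cuspidal representation of $A_G\backslash G(\A)$ that is \textbf{not CAP}: it is not nearly equivalent to a constituent of a representation induced from a cuspidal representation of a proper Levi subgroup. Assume that $\pi$ is unramified outside $S$. Let $\Pi$ be the set of cuspidal representations that agree with $\pi$ outside $S$ and have the same infinitesimal character. Let $K_f(x,y)=\sum_{\gamma\in G(F)}f(x^{-1}\gamma y)$ be the kernel of $f$ acting on $L^2([G])$, and let $K_{\Pi(f)}$ be the kernel of its restriction to the $\Pi$-isotypic subspace. Finally, let $\|x\|_{[G]}$ be the height of \S\ref{ssec-ht}.

\begin{thm}\label{thm-rel}
Let $f=f_S\otimes 1_{K^S}$ be $K_\infty$-finite. Assume that its component at some finite place $u\in S$ where $G$ splits is the unit of the Iwahori--Hecke algebra. There are $f_n\in C_c^\infty(A_G\backslash G(\A))$, obtained from $f$ by applying multipliers and changing the component at $u$, such that:
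\begin{enumerate}
\item every $\gamma\in G(F)$ with a $G(\A)$-conjugate in the support of $f_n$ is strongly regular and elliptic;
\item for every $N$ one has $\sup_x\|x\|_{[G]}^N\,|K_{f_n}(x,x)-K_{\Pi(f)}(x,x)|\to0$.
\end{enumerate}
Consequently, let $H\leq G\times G$ be the diagonal image of a connected group $H_0\leq G$ that is a direct product of a reductive and a unipotent group. For every quasi-character $\chi$ as in \cite{GH} one has
\begin{equation}\label{eq-rel}
\sum_{\pi'\in\Pi}\rtr\pi'(f)=\lim_{n\to\infty}\sum_\gamma\tau(H_\gamma)\mathrm{RO}^\chi_\gamma(f_n),
\end{equation}
where $\gamma$ runs over the relevant $H_0(F)$-classes of strongly regular elliptic elements of $G(F)$.
\end{thm}

\noindent The notation in \eqref{eq-rel} is that of \cite{GH}. The left side is the integral of $\chi(h)K_{\Pi(f)}(h,h)$ over the adelic quotient of $H_0$, and the right side involves volumes and $\chi$-twisted orbital integrals for $H_0$. For $\chi=1$ and suitable $f$, the left side is a sum of the restriction norms counted by the relative Weyl law of \cite{GH}. The condition at $u$ excludes no $\pi$, since we may add to $S$ a split place where $\pi$ is unramified. We do not treat general subgroups of $G\times G$, nor twisted trace formulas.

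The closest earlier work is the following. Flicker and Kazhdan \cite{FK} and Flicker \cite{F1,F2,F3} used the product formula and very regular Iwahori functions to remove non-elliptic terms. This gave unrestricted identities for groups of rank one such as $\mathrm{GL}_2$ and $\mathrm{U}_3$, while the application to $\mathrm{GL}_n$ in \cite{F3} retains a supercuspidal place. We use their functions in \S\ref{sec-rel}, and our $\phi$ is a variant of these and of Labesse's elementary functions \cite{Lab}. Beuzart-Plessis, Liu, Zhang and Zhu \cite{BLZZ}, building on Lindenstrauss and Venkatesh \cite{LV}, isolate non-CAP representations by Schwartz multipliers. Their functions are not compactly supported and do not remove the non-elliptic terms, but Lemma \ref{lem-kill} below is one step of their argument. Separating discrete from continuous spectrum by powers of a multiplier is an idea from \cite{AC}. The expansion of the weight in \S\ref{sec-geo} is a form of Arthur's splitting formula.

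The paper is arranged as follows. After fixing notation in \S\ref{sec-prelim}, we treat the spectral side in \S\ref{sec-spec} and the geometric side in \S\ref{sec-geo}. The function $\phi$ is constructed in \S\ref{sec-aux}. Theorem \ref{thm-main} and its corollaries are deduced in \S\ref{sec-comp}, and Theorem \ref{thm-rel} is proved in \S\ref{sec-rel}.

\section{Preliminaries and notation}\label{sec-prelim}

\subsection{Central characters and heights}\label{ssec-ht}

For the sake of endoscopy we allow a central torus $Z\leq G$ and a unitary character $\zeta$ of $Z(F)\backslash A_GZ(\A)$. All representations have $A_GZ(\A)$ acting by $\zeta$. Let $\HH(G)$ be the space of smooth $K_\infty$-finite functions on $G(\A)$ that transform by $\zeta^{-1}$ and have compact support modulo $A_GZ(\A)$. The corresponding trace formula is obtained from the usual one by integrating over $Z(F)\backslash A_GZ(\A)$; see \cite[\S3.1]{A13}. The introduction is the case $Z=1$, $\zeta=1$.

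Fix an $F$-basis of $\mathfrak g=\mathrm{Lie}\,G$. Let $\|g\|_v\geq1$ be the larger of the operator norms of $\Ad(g)^{\pm1}$ for the sup norm attached to $|\cdot|_v$. Put $\|g\|=\prod_v\|g\|_v$ and $\|x\|_{[G]}=\inf_{\gamma\in G(F)}\|\gamma x\|$. For a parabolic subgroup $P=MN$ let $\chi_P$ be the character $\det(\Ad|\mathrm{Lie}\,N)$ of $M$. Its value at $\gamma$ is a product of eigenvalues of $\Ad(\gamma)$, so
\begin{equation}\label{eq-chi}
\big|\log|\chi_P(\gamma)|_v\big|\leq\dim G\cdot\log\|x^{-1}\gamma x\|_v\qquad(\gamma\in M(F_v),\ x\in G(F_v)).
\end{equation}

\subsection{Parameters and multipliers}\label{ssec-mult}

Let $X$ be the cocharacter lattice of a maximal torus of $(G/Z)_{\overline F}$ and let $W_G$ be the Weyl group. Fix a finite reflection group $W$ with $W_G\leq W\leq\mathrm{Aut}(X)$, and an inner product on $X_\RR$ invariant under $W$ and the Galois group. For Theorem \ref{thm-main} one takes $W=W_G$. Finitely many groups are \textbf{compatible} if they are given with the same $X$, $W$ and inner product. We identify Euclidean spaces with their duals and put
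$$
\Th:=\mathrm{Hom}(X,\CC^\times),\qquad\fh:=X_\RR^{[F:\QQ]},\qquad W_\infty:=W^{[F:\QQ]}.
$$

A set of places $\VV$ is \textbf{admissible} if it consists of all but finitely many of the finite places that split completely in some finite Galois extension of $F$. We require that at these places the groups be split, all data be unramified, and the given test functions be the unit of the spherical Hecke algebra.

An irreducible representation $\pi$ has an infinitesimal character $\nu(\pi)\in\fh_\CC$. If it is unramified at $v\in\VV$, it has a Satake parameter $t_v(\pi)\in\Th$. Both are defined up to the Weyl group. For general $\zeta$ the usual parameters lie in translates of $\fh_\CC$ and $\Th$, and we measure them from base points. These are part of the data. They must be fixed by the Weyl group of $G$ and be unitary at the finite places, and in the introduction they are trivial.

A \textbf{multiplier} is a finite sum of functions
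$$
h(\xi,(t_v))=\widehat\alpha(\xi)\prod_{v\in\VV}b_v(t_v).
$$
Here $\widehat\alpha(\xi)=\int_\fh e^{\langle\xi,H\rangle}\alpha(H)\,dH$ for a compactly supported $W_\infty$-invariant distribution $\alpha$ on $\fh$, and $b_v\in\CC[\Th]^W$ equals $1$ for almost all $v$. Write $h(\pi)$ for the value of $h$ at the parameters of $\pi$. We identify $b_v$ with a spherical function by the Satake isomorphism.

By Arthur's multiplier theorem \cite[Theorem III.4.2]{A83}, for $f\in\HH(G)$ there is $f_h\in\HH(G)$ with $\pi(f_h)=h(\pi)\pi(f)$ for all $\pi$. That theorem also controls supports. Say that $\widehat\alpha$ has \textbf{radius} $R$ if $\alpha$ is supported in the ball of radius $R$. Then
\begin{equation}\label{eq-supp}
\log\|y\|\leq C_f+C_0R\quad\text{on the support of }f_{\widehat\alpha},
\end{equation}
where $C_0$ is independent of $f$ and neither constant depends on $\alpha$.

Call $\mu\in X$ \textbf{generic} if $\langle\chi_P,w\mu\rangle\neq0$ for all $w\in W$ and all proper parabolic subgroups $P$ over $\overline F$ containing the maximal torus, in each of the groups considered. This excludes finitely many hyperplanes. We fix a generic $\mu$ and put
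$$
m_k(t):=\sum_{w\in W}t(w\mu)^k\qquad(1\leq k\leq|W|).
$$
A scalar multiple of one of these $|W|$ functions is called \textbf{special}.

\subsection{The trace formula}\label{ssec-tf}

Let $J(f)$ be the common value of the two sides of Arthur's noninvariant trace formula \cite{A05}. The spectral side is a finite linear combination of integrals
$$
\int_{i(\fa_L^G)^*}\tr\big(\mathcal M_L(P,\lambda)M_P(s,0)\mathcal I_P(\lambda,f)\big)\,d\lambda .
$$
Here $M\leq L$ are Levi subgroups, $P$ has Levi factor $M$, $s$ is a Weyl element, and $\mathcal I_P(\lambda)$ is induced from the discrete spectrum of $M$. The other two operators do not depend on $f$. By Finis, Lapid and M\"uller \cite[Corollary 1]{FLM}, these integrals converge absolutely in the trace norm.

Decompose the discrete spectrum of $M$ into isotypic components $\sigma$, taken trivial on $A_M\cap G(\A)^1$. We call $\FF=(M,L,s,\sigma)$ a \textbf{family} and put $\fb=\fb_\FF=(\fa_L^G)^*$. Taking traces of diagonal blocks gives an absolutely convergent expansion
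\begin{equation}\label{eq-spec}
J(f)=\sum_\FF\int_{i\fb}\Phi_\FF(\lambda,f)\,d\lambda,\qquad\Phi_\FF(\lambda,f_h)=h(\sigma_\lambda)\Phi_\FF(\lambda,f).
\end{equation}
The parameters of $\sigma_\lambda$ are $\nu(\sigma)+\lambda$ and $t_v(\sigma)q_v^{-\lambda}$, where $q_v$ is the norm of $v$.

By definition, $I_\disc$ is the sum of the terms with $\fb=0$. It is a combination of irreducible unitary characters, and it depends on no choice of parabolic or compact subgroups. By transport of structure,
\begin{equation}\label{eq-inv}
a(\pi\circ\Ad\delta)=a(\pi)\qquad(\delta\in G_\ad(F)).
\end{equation}
From now on $I_{\disc,\nu}$ denotes the subsum with $\nu(\pi)\in W_\infty\nu$.

Once a type is fixed, we discard the families for which $\Ind\sigma$ has no vector of that type, since they contribute zero. For $t\in\Th$ define $\ell_v(t)\in X_\RR$ by $|t(\beta)|=q_v^{\langle\ell_v(t),\beta\rangle}$ for $\beta\in X$.

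\begin{lem}\label{lem-facts}
For the families of a fixed type the following hold.
\begin{enumerate}
\item The real and imaginary parts of $\nu(\sigma)$ are orthogonal to $\fb$.
\item The vectors $\re\nu(\sigma)$ are bounded, and only finitely many families have $\nu(\sigma)$ in a given bounded set.
\item The vectors $y=\ell_v(t_v(\sigma))$ are bounded independently of $v$ and $\sigma$, and $-y\in W_My$.
\end{enumerate}
\end{lem}

\begin{proof}
The form $\nu(\sigma)$ vanishes on $\fa_M^G$. An inner product invariant under the Weyl and Galois groups identifies $\fa_M^G$ with $(\fa_M^G)^*$, which gives (1).

In (2), $\sigma$ has bounded level and contains one of finitely many $K_\infty\cap M$-types. This leaves finitely many possibilities for the discrete series in the Langlands data of $\sigma_\infty$. The real part of the continuous parameter is bounded by unitarity \cite[IV.5.2]{BW}. The finiteness follows from \cite{Mu}.

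For (3), a unitary spherical representation has a bounded spherical function, so $y$ lies in the convex hull of $W_M\rho_M$. It is also isomorphic to its Hermitian dual, so $-y\in W_My$.
\end{proof}

\section{The spectral side}\label{sec-spec}

In this section and the next we work with finitely many compatible groups, each with a fixed type, and with an admissible set $\VV$. The word ``family'' refers to a family for any of these groups.

A \textbf{target} is the parameter $(\nu,c)$, $c=(c_v)_{v\in\VV}$, of a family with $\fb=0$. Let $I_{\disc,\nu,c}$ be the part of $I_\disc$ with this parameter, taken modulo $W_\infty$ at infinity and modulo $W$ at each $v$. A family is \textbf{adjacent} to the target if $\sigma_\lambda$ has this parameter for some \emph{complex} $\lambda\in\fb_\CC$.

\begin{thm}\label{thm-spec}
Fix a target $(\nu,c)$ and an integer $r\geq0$. There are $R>0$ and archimedean multipliers $g_n$ of radius $Rn$ with the following property. Let $v_{n,0},\dots,v_{n,r}\in\VV$ be distinct places with $\log q_{v_{n,j}}=O(n)$. Then there are special functions $b_{n,j}$ at these places, and a multiplier $z$ independent of $n$, such that $h_n:=zg_n\prod_jb_{n,j}$ satisfies
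$$
\lim_{n\to\infty}J(f_{h_n})=I_{\disc,\nu,c}(f)
$$
for each of the groups and every $f$ of the given type.
\end{thm}

No multiplier can vanish on an adjacent family without vanishing at the target, by analytic continuation. So we kill only non-adjacent families, and control the adjacent ones by convexity.

\begin{lem}[compare \cite{LV,BLZZ}]\label{lem-kill}
If $\FF$ is not adjacent to $(\nu,c)$, there is a multiplier $z$ with $z(\nu,c)=1$ and $z(\sigma_\lambda)=0$ for all $\lambda\in\fb_\CC$.
\end{lem}

\begin{proof}
Let $p$ be the orthogonal projection onto $\fb_\CC$. For each $w\in W_\infty$ we construct a function $e_w(\xi,t)$ that is nonzero at $(\nu,c)$ and vanishes whenever $w\xi=\nu(\sigma)+\lambda$ and $t=t(\sigma_\lambda)$ with $\lambda\in\fb_\CC$.

If $w\nu\notin\nu(\sigma)+\fb_\CC$, an affine function of $\xi$ will do. Otherwise, by non-adjacency, there are $v$ and $b\in\CC[\Th]^W$ with $b(c_v)\neq b(t_v(\sigma_{p(w\nu)}))$. We then take
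$$
e_w(\xi,t)=b(t_v)-b(t_v(\sigma_{p(w\xi)})).
$$
The second term is a finite linear combination of exponentials $e^{\langle\xi,H\rangle}$ with $H\in\fh$, so it is the transform of a compactly supported distribution.

Put $e=\prod_we_w$. Choose a polynomial $Q$ that equals $1$ at $\nu$ and vanishes on the rest of $W_\infty\nu$. Then $\sum_wQ(w\xi)e(w\xi,t)$ is a multiplier that vanishes on the family and not at $(\nu,c)$.
\end{proof}

\begin{lem}\label{lem-hecke}
There is a constant $\kappa$ such that for every $v\in\VV$ some special function $b_v$ satisfies $b_v(c_v)=1$ and, for $\lambda\in i\fb$,
$$
|b_v(\sigma_\lambda)|\leq\begin{cases}\kappa&\text{if $\FF$ is adjacent,}\\ \kappa q_v^\kappa&\text{for every $\FF$.}\end{cases}
$$
\end{lem}

\begin{proof}
By Newton's identities, the first $N$ power sums of $N$ complex numbers vanish only if all the numbers do. By compactness and homogeneity there is thus $\varepsilon>0$, depending only on $|W|$, such that for some $k\leq|W|$
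$$
|m_k(c_v)|\geq\varepsilon\max_wq_v^{k\langle x,w\mu\rangle},\qquad x:=\ell_v(c_v).
$$
Take $b_v=m_k/m_k(c_v)$. Since $-x\in Wx$, the maximum is at least $1$. The second bound now follows from Lemma \ref{lem-facts}(3).

Suppose that $\FF$ is adjacent, and put $y=\ell_v(t_v(\sigma))$. Then $y+\eta\in Wx$ for a vector $\eta$ fixed by $W_M$. Since $-y\in W_My$, also $-y+\eta\in Wx$, and hence $y-\eta\in-Wx=Wx$. So $y$ lies in the convex hull of $Wx$, and
$$
\max_w\langle y,w\mu\rangle\leq\max_w\langle x,w\mu\rangle .
$$
Imaginary twists do not change $y$, so $|b_v(\sigma_\lambda)|\leq|W|/\varepsilon$.
\end{proof}

\begin{lem}\label{lem-peak}
There is a function $g$, the transform of an element of $C_c^\infty(\fh)$, such that $g(\nu)=1$ and $|g(\xi)|<1$ whenever $\xi\neq\nu$ and $\xi\in W_\infty(\nu(\sigma)+i\fb)$ for an adjacent family.
\end{lem}

\begin{proof}
Put $x=\re\nu$. By Lemma \ref{lem-facts}(1), an adjacent family has $\|\nu(\sigma)\|\leq\|\nu\|$ and $\|\re\nu(\sigma)\|\leq\|x\|$. There are therefore finitely many such families, and the real parts of the $\xi$ in question form a finite set $Y$ in the ball of radius $\|x\|$.

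Each $y\in Y\setminus\{x\}$ satisfies $\langle y-x,H\rangle<0$ at $H=x$, and hence on a small ball about $x$. Let $\alpha$ be a smooth probability density supported in that ball, and put
$$
g(\xi)=\int_\fh e^{\langle\xi-\nu,H\rangle}\alpha(H)\,dH .
$$
If $\re\xi\in Y\setminus\{x\}$, the exponential has modulus less than $1$. If $\re\xi=x$ and $\xi\neq\nu$, it is a nonconstant unitary character. In both cases $|g(\xi)|<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-spec}]
Let $W_{\infty,\nu}$ be the stabilizer of $\nu$ and put
$$
g_n(\xi)=|W_{\infty,\nu}|^{-1}\sum_{w\in W_\infty}g(w\xi)^n .
$$
This multiplier has radius $Rn$ for some $R$. Given the places, choose $b_{n,j}$ by Lemma \ref{lem-hecke} and put $b_n=\prod_jb_{n,j}$. For imaginary $\lambda$ we have $|b_n(\sigma_\lambda)|\leq\kappa^{r+1}$ on the adjacent families. For some constant $C$ we have $|b_n(\sigma_\lambda)|\leq e^{Cn}$ on all families.

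The function $g$ tends to zero at infinity in vertical strips. By Lemma \ref{lem-facts}(1) and (2), all but finitely many families therefore satisfy
\begin{equation}\label{eq-far}
|g|\leq e^{-C-1}\quad\text{on }W_\infty(\nu(\sigma)+i\fb).
\end{equation}
Let $z$ be the product of the multipliers of Lemma \ref{lem-kill} over the finitely many non-adjacent families that fail \eqref{eq-far}. By \eqref{eq-spec},
$$
J(f_{h_n})=\sum_\FF\int_{i\fb}(g_nb_n)(\sigma_\lambda)\Phi_\FF(\lambda,f_z)\,d\lambda .
$$

The families used to define $z$ contribute nothing. On those satisfying \eqref{eq-far} we have $|g_nb_n|\leq|W_\infty|e^{-n}$. On an adjacent family $g_nb_n$ is uniformly bounded, and it tends to $0$ unless $\nu(\sigma)+\lambda\in W_\infty\nu$. The exceptional $\lambda$ form a finite set, which has measure zero when $\fb\neq0$. Finally, the adjacent families with $\fb=0$ are exactly the terms of $I_{\disc,\nu,c}$. On these $z=b_n=1$ and $g_n\to1$. The expansion of $J(f_z)$ converges absolutely, so dominated convergence completes the proof.
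\end{proof}

\section{The geometric side}\label{sec-geo}

Say that $f$ has \textbf{regular support} if at some finite place it is supported on strongly regular elements. Let $r$ be the rank of $X$.

\begin{thm}\label{thm-geo}
For every $R>0$ there are, for large $n$, distinct places $v_{n,0},\dots,v_{n,r}\in\VV$ with $\log q_{v_{n,j}}=O(n)$ and the following property. Let $g_n$ be archimedean multipliers of radius $Rn$, let $b_{n,j}$ be special functions at $v_{n,j}$, and put $h_n=g_n\prod_jb_{n,j}$. For each of the groups $G$ and each $f\in\HH(G)$ with regular support, of whatever type,
$$
J(f_{h_n})=I_\el(f_{h_n})
$$
for all sufficiently large $n$.
\end{thm}

We first record two local properties of special functions.

\begin{lem}\label{lem-special}
There is an integer $B\geq1$, independent of $v\in\VV$, with the following property. Let $b$ be special, let $P=MN$ be a proper parabolic subgroup of $G_{F_v}$, and let $\gamma\in M(F_v)$ be strongly regular in $G$.
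\begin{enumerate}
\item If a conjugate of $\gamma$ lies in the support of $b$, then $|\val_v\chi_P(\gamma)|\leq B$.
\item If $\val_v\chi_P(\gamma)=0$, then the orbital integral of $b$ at $\gamma$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
By triangularity of the Satake transform, $m_k$ is supported modulo $Z$ on double cosets $K_v\beta(\varpi_v)K_v$ with $\beta$ in the convex hull of $Wk\mu$. Thus (1) follows from \eqref{eq-chi}.

For (2) we may assume that $P$ is standard. By descent, the orbital integral is a multiple of the orbital integral on $M(F_v)$ of the constant term of $b$. This constant term is the spherical function on $M(F_v)$ with the same Satake transform. The Satake isomorphism for $M$ respects the grading by $\val_v\chi_P$. Hence on the support of the constant term, $\val_v\chi_P$ takes only the values $k\langle\chi_P,w\mu\rangle$. None of these is zero, because $\mu$ is generic.
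\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-geo}]
Choose $C_1\geq2\dim G\cdot(C_0R+1)$ for all the groups, and put $D=4B+2$. By the Chebotarev density theorem, for large $n$ there are places $v_j=v_{n,j}\in\VV$ with
\begin{equation}\label{eq-lac}
D^jC_1n\leq\log q_{v_j}\leq2D^jC_1n\qquad(0\leq j\leq r).
\end{equation}
For large $n$ the function $f$ is the unit at $v_j$, so the component of $f_{h_n}$ there is $b_{n,j}$.

Since $f_{h_n}$ has regular support, only strongly regular classes contribute to its coarse geometric expansion. By \cite[\S8]{A78} (see also \cite[\S\S11, 18]{A05}), the elliptic ones give $I_\el(f_{h_n})$. Each of the others gives a multiple of
\begin{equation}\label{eq-woi}
\int_{G_\gamma(\A)\backslash G(\A)}f_{h_n}(x^{-1}\gamma x)v_M(x)\,dx ,
\end{equation}
where $M$ is a proper Levi subgroup containing $G_\gamma$. The weight $v_M(x)$ is the volume in $\fa_M^G$ of the convex hull of the points $-H_Q(x)$, with $Q$ running over the parabolic subgroups with Levi factor $M$. Fix one such subgroup $P$. We show that \eqref{eq-woi} vanishes once $n\geq C_f$. We may assume that the integrand is not identically zero.

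Put $k_j=\val_{v_j}\chi_P(\gamma)$. Then $|k_j|\leq B$ by Lemma \ref{lem-special}(1). Apply the product formula to $\chi_P(\gamma)\in F^\times$, and bound the other places by \eqref{eq-chi} and \eqref{eq-supp}. This gives
$$
\Big|\sum_jk_j\log q_{v_j}\Big|\leq\dim G\cdot(C_f+C_0Rn)\leq\tfrac12C_1n .
$$
If $j$ were the largest index with $k_j\neq0$, then by \eqref{eq-lac} the left side would be at least
$$
\Big(D^j-2B\frac{D^j-1}{D-1}\Big)C_1n\geq C_1n .
$$
So every $k_j$ is zero. By Lemma \ref{lem-special}(2), the orbital integral of $b_{n,j}$ at $\gamma$ vanishes for every $j$.

Let $d=\dim\fa_M^G\leq r$, and translate the convex hull by $H_P(x)$. Arthur's formula for its volume \cite[\S17]{A05} then reads
$$
v_M(x)=\sum_Qc_Q\Big(\sum_v\langle\Lambda,H_P(x_v)-H_Q(x_v)\rangle\Big)^d ,
$$
where $\Lambda$ is a fixed vector in general position and the $c_Q$ are constants. Each local summand is left invariant under $M(F_v)$. Expand the $d$th power. A monomial involves at most $d$ of the $r+1$ places $v_j$, so it is independent of $x_{v_j}$ for some $j$. Its contribution to \eqref{eq-woi} has the orbital integral of $b_{n,j}$ as a factor, and is therefore zero.
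\end{proof}

\section{The auxiliary place}\label{sec-aux}

We now show that regular support can be arranged without changing $I_{\disc,\nu}$.

Let $u$ be a place in an admissible set, and let $T\leq G_{F_u}$ be a split maximal torus in good position relative to $K_u$. Let $\val:T(F_u)\to X$ be the valuation map. An element of $G(F_u)$ is \textbf{$W$-regular} if it is conjugate to some $m\in T(F_u)$ such that $\val(m)$ has trivial stabilizer in $W$. Such elements are strongly regular.

An element whose Newton point is regular lies in a split maximal torus, namely the centralizer of its Newton cocharacter. So $W$-regularity is a condition on the Newton point. It therefore defines an open and closed set, invariant under stable conjugacy. For $b\in\CC[\Th]^W$ let $b^\reg$ be the product of the spherical function $b$ with the characteristic function of this set.

\begin{prop}\label{prop-aux}
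Fix compatible groups, types, an admissible set $\VV$, and $\nu$. There are $u\in\VV$ and $b\in\CC[\Th]^W$ such that
$$
I_{\disc,\nu}(f^u\otimes b^\reg)=I_{\disc,\nu}(f)
$$
for each of the groups and every $f$ of the given type.
\end{prop}

We need one local and one global lemma. Fix a Borel subgroup $B_0\supset T$, with open chamber $\mathcal C_G\subset X_\RR$. The \textbf{exponents} of a representation of $G(F_u)$ are the unramified characters occurring in its normalized Jacquet module along $B_0$. We count them with multiplicity and view them in $\Th$. An irreducible representation has an exponent if and only if it has an Iwahori-fixed vector. For $t\in\Th$ and $x=\ell_u(t)$ put
$$
\omega_G(t)=\begin{cases}|W_{G,x}|^{-1}&\text{if }x\in\overline{\mathcal C_G},\\0&\text{otherwise,}\end{cases}
$$
where $W_{G,x}$ is the stabilizer of $x$. Let $\omega_G(\tau)$ be the sum of $\omega_G(t)$ over the exponents of $\tau$.

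\begin{lem}\label{lem-local}
Let $\mathcal P$ be a $T_\ad(F_u)$-orbit of irreducible representations of $G(F_u)$. If $\mathcal P$ has no $K_u$-spherical member, then $\omega_G$ vanishes on $\mathcal P$. Otherwise it has exactly one, $T_\ad(\OO_u)$ acts trivially on $\mathcal P$, and $\sum_{\tau\in\mathcal P}\omega_G(\tau)=1$.
\end{lem}

\begin{proof}
Let $t\in\Th$ have $x=\ell_u(t)\in\overline{\mathcal C_G}$. Let $P=MN$ be the standard parabolic subgroup with $W_M=W_{G,x}$. The principal series of $M(F_u)$ attached to $t$ is unitary up to a twist, so it is a direct sum of essentially tempered irreducible representations $\rho_k$.

The $\rho_k$ form a single $T_\ad(F_u)$-orbit. Indeed, embed $G$ in a split group with connected center and the same derived group. Its Levi subgroups have connected center, so their unitary unramified principal series are irreducible \cite{Ke}, and the claim follows by restriction.

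By the Langlands classification, $\Ind_P\rho_k$ has a unique irreducible subrepresentation $\tau_k$. The $\tau_k$ again form one orbit. Their direct sum is the image of the convergent intertwining operator from the opposite parabolic subgroup. By the Gindikin--Karpelevich formula this image contains the spherical vector. So exactly one $\tau_k$ is spherical, and the $\tau_k$ are pairwise non-isomorphic. The group $T_\ad(\OO_u)$ fixes the spherical member, and hence all members, as $T_\ad$ is commutative. Every spherical representation arises in this way.

The representation $\Ind_{B_0}t$ has exactly $|W_M|$ exponents at which $\omega_G\neq0$, namely the $wt$ with $w\in W_M$. These are the exponents of $\bigoplus\rho_k$, and by Frobenius reciprocity they all occur in $\bigoplus\tau_k$. Thus $\sum_k\omega_G(\tau_k)=1$. Finally, an irreducible representation with exponent $t$ embeds in $\Ind_{B_0}t$, so it is one of the $\tau_k$.
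\end{proof}

Now let $T$ be a maximal $F$-torus of $G$. Enlarge $S$ so that $T\leq G$ extends to a maximal torus of a reductive group over the $S$-integers, with $K_v=G(\OO_v)$ for $v\notin S$.

\begin{lem}\label{lem-global}
There is a finite extension $E'/F$ splitting $T$ with the following property. If $u\notin S$ splits completely in $E'$, then every coset in $T_\ad(F_u)/T_\ad(\OO_u)$ contains some $\delta\in T_\ad(F)$ that lies in the image of $G(F_v)$ for $v\in S$ and in $T_\ad(\OO_v)$ for $v\notin S\cup\{u\}$.
\end{lem}

\begin{proof}
Let $E/F$ be a totally complex Galois extension splitting $T$. For $v\in S$ the image of $G(F_v)$ in $G_\ad(F_v)$ is an open subgroup. So there is a modulus $\mathfrak m$ of $E$, supported above $S$, such that $N_{E/F}(\beta(e))$ lies in these images for all $\beta\in X_*(T_\ad)$ and all $e\in E^\times$ with $e\equiv1\bmod\mathfrak m$. At the infinite places this is automatic, since $T_\ad(\CC)$ is connected.

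Let $E'$ be the ray class field of $E$ modulo $\mathfrak m$. If $u$ splits completely in $E'$, then a prime of $E$ above $u$ has a generator $\varpi\equiv1\bmod\mathfrak m$. The element $\delta=N_{E/F}(\beta(\varpi))$ has the required properties away from $u$. The other conjugates of $\varpi$ are units at the chosen prime, so $\delta\in\beta(\varpi)T_\ad(\OO_u)$. As $\beta$ varies we obtain every coset.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-aux}]
Choose $u\in\VV$ to which Lemma \ref{lem-global} applies for every group. Write
$$
I_{\disc,\nu}(f^u\otimes\phi)=\sum_\tau n_f(\tau)\tr\tau(\phi),\qquad n_f(\tau)=\sum_{\pi_u\cong\tau}a(\pi)\tr\pi^u(f^u),
$$
where $\nu(\pi)\in W_\infty\nu$. Conjugation by an element $\delta$ of Lemma \ref{lem-global} preserves $\tr\pi^u(f^u)$. By \eqref{eq-inv} and Lemma \ref{lem-local}, $n_f$ is therefore constant on each orbit with a spherical member. Using Lemma \ref{lem-local} again, we obtain
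\begin{equation}\label{eq-omega}
\sum_\tau n_f(\tau)\omega_G(\tau)=\sum_{\tau\text{ spherical}}n_f(\tau)=I_{\disc,\nu}(f).
\end{equation}

Apply Lemma \ref{lem-facts}(2) with Iwahori level at $u$. It shows that the exponents of all $\tau$ with $n_f(\tau)\neq0$ lie in a finite $W$-stable set $\Sigma\subset\Th$, independent of $f$ and of the group.

Let $\mathcal C$ be an open chamber of $W$, and define $\omega$ like $\omega_G$, with $(W,\mathcal C)$ in place of $(W_G,\mathcal C_G)$. The span of the monomials $t\mapsto t(\beta)$, $\beta\in X\cap\mathcal C$, is closed under products, separates points, and has no common zero. So it contains a function $b_0$ that equals $\omega$ on $\Sigma$. Put $b=\sum_{w\in W}wb_0$.

For a given group, let $b^+$ be the sum of the $wb_0$ with $w\mathcal C\subset\mathcal C_G$. Exactly $|W_x|$ chambers of $W$ contain a given point $x$ in their closure. Of these, $|W_x|/|W_{G,x}|$ lie in $\mathcal C_G$ if $x\in\overline{\mathcal C_G}$, and none do otherwise. Hence $b^+=\omega_G$ on $\Sigma$.

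We compute $\tr\tau(b^\reg)$ by the Weyl integration formula. Only the $m\in T(F_u)$ with $\val(m)\in\mathcal C_G$ enter. There the normalized orbital integral of $b$ is the coefficient of its Satake transform at $\val(m)$. By Casselman's theorem \cite{Ca}, the normalized character of $\tau$ there is the character of its normalized Jacquet module. So $\tr\tau(b^\reg)$ is the sum of $b^+(t)$ over the exponents of $\tau$. This equals $\omega_G(\tau)$ whenever $n_f(\tau)\neq0$, and \eqref{eq-omega} gives the proposition.
\end{proof}

\section{Comparison of trace formulas}\label{sec-comp}

\subsection{Proof of Theorem \ref{thm-main}}

Theorem \ref{thm-main} is the case of one group in the following statement.

\begin{thm}\label{thm-family}
Fix compatible groups $G_1,\dots,G_m$, a type for each, an admissible set $\VV$, and $\nu$. There are $u\in\VV$, $b\in\CC[\Th]^W$, and multipliers $h_n$ for $\VV\setminus\{u\}$ such that
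$$
I^{G_j}_{\disc,\nu}(f)=\lim_{n\to\infty}I^{G_j}_\el\big((f^u\otimes b^\reg)_{h_n}\big)
$$
for every $j$ and every $f\in\HH(G_j)$ of the given type.
\end{thm}

\begin{proof}
Choose $u$ and $b$ by Proposition \ref{prop-aux}. The functions $\tilde f=f^u\otimes b^\reg$ have regular support and have fixed types. We apply \S\S\ref{sec-spec}--\ref{sec-geo} to these types and to $\VV\setminus\{u\}$.

Let $(\nu,c)$ be a target. Theorem \ref{thm-spec} provides $R$ and $g_n$. Given $R$, Theorem \ref{thm-geo} provides the places $v_{n,j}$. Given the places, Theorem \ref{thm-spec} provides $z$ and multipliers $h_{n,c}$ with $J(\tilde f_{h_{n,c}})\to I_{\disc,\nu,c}(\tilde f)$. Theorem \ref{thm-geo}, applied to $\tilde f_z$, lets us replace $J$ by $I_\el$ for large $n$.

By Lemma \ref{lem-facts}(2) there are finitely many inequivalent targets with infinitesimal character $\nu$. We take $h_n=\sum_ch_{n,c}$.
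\end{proof}

The comparison principle follows at once.

\begin{cor}\label{cor-comp}
Let $G_1,\dots,G_m$ be compatible, let $f_j\in\HH(G_j)$ and $a_j\in\CC$, and let $\VV$ be admissible. Suppose that
$$
\sum_ja_jI^{G_j}_\el\big((f_j^u\otimes b^\reg)_h\big)=0
$$
for all $u\in\VV$, all $b\in\CC[\Th]^W$, and all multipliers $h$ for $\VV\setminus\{u\}$. Then $\sum_ja_jI^{G_j}_{\disc,\nu}(f_j)=0$ for every $\nu$. \qed
\end{cor}

\subsection{Stabilization}\label{ssec-stab}

We use the conventions of \cite[\S3.2]{A13}. The symbol $G'$ runs over the elliptic endoscopic data of $G$. It also denotes a fixed $z$-extension of the endoscopic group, with its central character. We choose the auxiliary data to be unitary \cite[\S I.7]{MW}. Taking for $Z'$ the inverse image of $Z$ makes $G'$ compatible with $G$. The $L$-embedding supplies base points for which functorial transfer preserves $\nu(\pi)$ and $t_v(\pi)$.

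We use the following published results.
\begin{enumerate}
\item[(a)] Every factorizable $f\in\HH(G)$ has a factorizable transfer $f'\in\HH(G')$, equal to the unit almost everywhere. See \cite{Wa,Ngo}, and \cite[\S IV.3.4]{MW} for the $K_\infty$-finite form of Shelstad's archimedean theorem.
\item[(b)] At almost every place, transfer of spherical functions is given by the Satake isomorphisms \cite{Ha}. If $G$ is unramified at $v$ and the endoscopic datum is not, spherical functions at $v$ transfer to zero \cite[\S7]{Ko}. Only finitely many data are unramified outside a given finite set \cite{Lan}.
\item[(c)] Transfer commutes with archimedean multipliers. This holds because spectral transfer preserves infinitesimal characters \cite[\S IV.3]{MW}; see also \cite[I, \S7]{A02}.
\item[(d)] Let $S^{G'}_\el$ be the usual weighted sum of stable orbital integrals over strongly regular elliptic stable classes. If the $f'$ are supported at some place on strongly $G$-regular elements, then
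$$
I^G_\el(f)=\sum_{G'}\iota(G,G')S_\el^{G'}(f')
$$
by \cite{Lan} and \cite[\S6.4]{KS}.
\end{enumerate}

For quasi-split $G$ one defines inductively
\begin{equation}\label{eq-S}
S^G_{\disc,\nu}(f)=I^G_{\disc,\nu}(f)-\sum_{G'\neq G}\iota(G,G')S^{G'}_{\disc,\nu}(f').
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor-stab}]
By induction on the dimension of the derived group, assume that $S_{\disc,\nu}^{G'}$ is stable for all smaller quasi-split groups. Then \eqref{eq-S} is well defined for the quasi-split inner form $G^*$ of $G$. It suffices to prove the identity of the corollary for factorizable $f$ and \emph{every} choice of local transfers, including the transfer $f^*$ to $G^*$. Indeed, when $G=G^*$ the identity says that $S^G_{\disc,\nu}(f)=S^G_{\disc,\nu}(f^*)$, which is stability.

Choose transfers of the $f'$ to the proper endoscopic groups of the $G'$, and continue in this way. By (b), only finitely many groups receive a nonzero function. Repeated use of \eqref{eq-S} gives
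\begin{equation}\label{eq-tree}
I^G_{\disc,\nu}(f)-\sum_{G'}\iota(G,G')S^{G'}_{\disc,\nu}(f')=\sum_ja_jI^{G_j}_{\disc,\nu}(f_j).
\end{equation}
The groups $G_j$ are compatible, with $W=W_G$. Choose an admissible set $\VV$ on which (b) holds for all of them.

Now replace every $f_j$ by $(f_j^u\otimes b^\reg)_h$. An element is $W$-regular if and only if a matching element on an endoscopic group is. So by (b) and (c), all the transfer relations persist, including those in which the transfer is zero. A $W$-regular element is strongly regular relative to each of the groups above it. Thus (d) applies at every stage.

For quasi-split groups, (d) says that $S_\el$ obeys the recursion \eqref{eq-S}. Hence \eqref{eq-tree} holds for the modified functions, with the same $a_j$ and with elliptic distributions in place of discrete ones. Its left side is then zero, by (d) for $G$. Corollary \ref{cor-comp} shows that \eqref{eq-tree} itself vanishes.
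\end{proof}

\section{The relative formula}\label{sec-rel}

In this section $Z=1$, $\zeta=1$ and $W=W_G$. We let multipliers involve the spherical Hecke algebras at all places outside $S$, and we define adjacency using all these places. Lemma \ref{lem-kill} still holds. Its proof uses only that a Hecke eigenvalue of $\Ind\sigma_\lambda$ is a finite linear combination of functions $e^{\langle\lambda,H\rangle}$ with $H$ real.

We begin with a quantitative form of a standard fact from reduction theory.

\begin{lem}\label{lem-height}
There is a constant $C$ such that $\|x\|_{[G]}\leq C\|x^{-1}\gamma x\|^C$ for all $x\in G(\A)$ and all $\gamma\in G(F)$ lying in no proper parabolic $F$-subgroup.
\end{lem}

\begin{proof}
Conjugating $\gamma$, we may assume that $x$ lies in a Siegel set. Then $x=ak$, where $k$ lies in a fixed compact set, $a$ lies in a maximal split torus, and $|\alpha(a)|\gg1$ for all simple roots $\alpha$. It suffices to bound each $|\alpha(a)|$ by a power of $\|a^{-1}\gamma a\|$.

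Let $P=MN$ be the maximal parabolic subgroup attached to $\alpha$, and put $d=\dim N$. Let $V\subset\bigwedge^d\mathfrak g$ be the representation generated by the line $Fe_0=\bigwedge^d\mathrm{Lie}\,N$. The stabilizer of this line is $P$. Complete $e_0$ to a basis of weight vectors of $V$. The other weights are $\chi_P-\beta$, where $\beta$ is a nonempty sum of roots in $N$.

Since $\gamma\notin P(F)$, the vector $\gamma e_0$ has a nonzero coordinate $y\in F$ in one of these weights. The corresponding matrix entry of $a^{-1}\gamma a$ is the idele $y\beta(a)$. By the product formula its norm is $|\beta(a)|\gg|\alpha(a)|$. That norm is also $O(\|a^{-1}\gamma a\|^d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rel}]
By a diagonal argument it is enough to achieve (1) and (2) for one value of $N$ at a time.

Let $\Iw\leq G(F_u)$ be the Iwahori subgroup, of measure $1$. Take $\mu$ generic and strictly dominant, and let $\theta$ be the characteristic function of $\Iw\,\mu(\varpi_u)\,\Iw$. We use three standard facts (compare \cite{FK,F3}). The element $\theta$ is invertible in the Iwahori--Hecke algebra. For $k\geq1$, $\theta^k$ is the characteristic function of $\Iw\,\mu(\varpi_u)^k\,\Iw$. Every element of this double coset is conjugate into $\mu(\varpi_u)^kT(\OO_u)$.

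Only finitely many $\pi'\in\Pi$ have $\pi'(f)\neq0$. Choose a nonconstant polynomial $Q(Y)$ with $Q(0)\neq0$ such that $Q(\theta)$ annihilates their components at $u$. Let $P_m$ be the polynomial of degree less than $\deg Q$ with $Y^mP_m\equiv1\bmod Q$, and put
$$
\phi_m=\theta^mP_m(\theta).
$$
Then $\phi_m$ acts on these components as the unit of the Iwahori--Hecke algebra does. Also $\|\phi_m\|_{L^1}\leq e^{O(m)}$.

Let $g$ be the transform of a $W_\infty$-invariant element of $C_c^\infty(\fh)$ with $g(\nu(\pi))=1$, and let $R$ be its radius. Fix an integer $C_1$ with $C_1\log q_u>\dim G\cdot(C_0R+1)$. For a multiplier $z$ to be chosen below, put
$$
f_n=(f^u\otimes\phi_{C_1n})_{zg^n}.
$$

Suppose that a conjugate of $\gamma\in G(F)$ lies in the support of $f_n$. Then $\gamma$ is strongly regular. If it were not elliptic, $G_\gamma$ would lie in a Levi factor of a proper parabolic subgroup $P$. Genericity of $\mu$ would then give $|\val_u\chi_P(\gamma)|\geq C_1n$. For large $n$ this contradicts the product formula, by \eqref{eq-chi} and \eqref{eq-supp}. This proves (1).

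By Lemma \ref{lem-height} there are now constants $C_2,C_3$, \emph{independent of $z$}, such that for large $n$
\begin{equation}\label{eq-cut}
K_{f_n}(x,x)=0\ \text{ if }\|x\|_{[G]}>e^{C_2n},\qquad\|\phi_{C_1n}\|_{L^1}\leq e^{C_3n}.
\end{equation}

The Sobolev inequality on $[G]$ (see \cite{Be}) gives $N_0$ and finitely many $D_k$ in the archimedean enveloping algebra such that
\begin{equation}\label{eq-sob}
|\varphi(x)|\ll\|x\|_{[G]}^{N_0}\sum_k\|D_k\varphi\|_{L^2}
\end{equation}
for smooth $\varphi$ of the level of $f$. All the $f_n$ have this level. Put $A=(N+2N_0)C_2+C_3+1$.

By Langlands' spectral decomposition, $L^2([G])$ is a sum of direct integrals of the representations $\Ind\sigma_\lambda$. Here $\sigma$ is in the discrete spectrum of a Levi subgroup $M$, and $\lambda\in i(\fa_M^G)^*$. Since $\pi$ is not CAP, the only such families adjacent to the parameter of $\pi$ are the members of $\Pi$, and their isotypic subspaces are cuspidal. By Lemma \ref{lem-facts}, all but finitely many families of the type of $f$ satisfy $|g|\leq e^{-A}$. Use Lemma \ref{lem-kill} to choose $z$ with $z(\pi)=1$ that vanishes on all the exceptions outside $\Pi$.

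Let $E_n$ be the operator with kernel $K_{f_n}-K_{\Pi(f)}$. It is zero on $\Pi$ and on the families killed by $z$. On the remaining families its norm is at most $e^{-An}e^{C_3n}\|f_z\|_{L^1}$. The same bound holds for $D_kE_nD_l^*$, with $f_z$ replaced by one of its derivatives. Applying \eqref{eq-sob} in both variables gives
$$
|K_{f_n}(x,x)-K_{\Pi(f)}(x,x)|\ll\|x\|_{[G]}^{2N_0}e^{(C_3-A)n}.
$$
For $\|x\|_{[G]}\leq e^{C_2n}$ the quantity in (2) is therefore $O(e^{-n})$. For the other $x$ we have $K_{f_n}(x,x)=0$ by \eqref{eq-cut}. There $\|x\|_{[G]}^NK_{\Pi(f)}(x,x)$ tends to zero uniformly, because $K_{\Pi(f)}$ is a finite sum of products of cusp forms. This proves (2).

Finally, $|\chi(h)|\,\|h\|_{[G]}^{-N}$ is integrable over the adelic quotient of $H_0$ when $N$ is large. The unipotent factor has compact quotient, and for the reductive factor this is the estimate behind \cite[Proposition 1]{AGR}; see also \cite[Proposition A.1.1]{BP}. By (2), the integrals of $\chi(h)K_{f_n}(h,h)$ thus converge to the left side of \eqref{eq-rel}. The function $\sum_\gamma|f_n(x^{-1}\gamma x)|$ has compact support in $[G]$ by Lemma \ref{lem-height}. So each of these integrals may be unfolded over $H_0(F)$-conjugacy classes, as in \cite[\S4]{GH}. This gives the right side of \eqref{eq-rel}.
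\end{proof}

\end{document}
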